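\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[A converse to absolute continuity on lines]{A converse to absolute continuity on lines for quasiconformal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

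\begin{abstract}
For every set $E\subset\R^n$ of measure zero, $n\ge2$, we construct a quasiconformal mapping, with dilatation as close to $1$ as desired, whose derivative is infinite almost everywhere on the intersection of $E$ with every rectifiable curve. Consequently, a family of parallel lines can be mapped onto nowhere rectifiable curves if and only if it has measure zero. A second mapping has derivative zero in the same sense, and compresses almost all of every rectifiable subset of $E$ to a null set of the same dimension.
\end{abstract}

\maketitle

\section{Introduction}

A quasiconformal mapping of $\R^n$, $n\ge 2$, is absolutely continuous on almost every line in a given direction, and it has an invertible derivative at almost every point \cite{Ge,Va}. These theorems bound the measure of the exceptional set and say nothing else about it. We show that, as far as rectifiable curves can detect, there is nothing else to say: every set of measure zero is exceptional for some mapping.

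\begin{definition}
A homeomorphism $f\in W^{1,n}_{\mathrm{loc}}(\R^n;\R^n)$ is \emph{$K$-quasiconformal} if $\norm{Df}^n\le K\det Df$ almost everywhere. A set $N\subset\R^n$ is \emph{purely unrectifiable} if $\Hm^1(N\cap\Gamma)=0$ for every rectifiable curve $\Gamma$. Here $\Hm^k$ is the $k$-dimensional Hausdorff measure.
\end{definition}

\begin{theorem}\label{expand}
Let $n\ge2$ and $K>1$, and let $E\subset\R^n$ have Lebesgue measure zero. Then there are a $K$-quasiconformal mapping $f\colon\R^n\to\R^n$ and a purely unrectifiable Borel set $N$ such that
\begin{equation}\label{infinite}
\lim_{y\to x}\frac{\abs{f(y)-f(x)}}{\abs{y-x}}=\infty\qquad\text{for every }x\in E\setminus N.
\end{equation}
\end{theorem}

The set $E$ need not be closed, and it may have Hausdorff dimension $n$. One mapping serves all rectifiable curves at once. For parallel lines we obtain the exact converse of the absolute continuity theorem.

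\begin{corollary}\label{lines}
Let $n\ge2$, $K>1$ and $Y\subset\R^{n-1}$. The following are equivalent.
\begin{enumerate}[(i)]
\item $Y$ has $(n-1)$-dimensional measure zero.
\item There is a $K$-quasiconformal mapping $f\colon\R^n\to\R^n$ such that, for every $y\in Y$, no nondegenerate subarc of $f(\R\times\{y\})$ is rectifiable.
\end{enumerate}
\end{corollary}

Kovalev and Onninen \cite{KO} found such a mapping when $n=2$ and $Y$ is countable, by summing solutions of the reduced Beltrami inequality. Balogh, Monti and Tyson \cite[Problem~6.4]{BMT} asked whether $Y$ can be uncountable. Bishop, Hakobyan and Williams \cite{BHW} showed that it can. For each gauge $h$ with $\limsup_{t\to0}h(t)/t=\infty$ they constructed one compact set $Y\subset\R$ of infinite $h$-measure with this property, for a fixed value of $K$. Examples in space were given in \cite{BTW}, and hyperplanes were treated in \cite{Bi99,DT}. In these constructions the set is either countable or has a self-similar or lattice structure which the mapping follows. In Corollary~\ref{lines} it is arbitrary.

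Property \eqref{infinite} implies that the volume derivative $\lim_{r\to0}\abs{f(B(x,r))}/\abs{B(x,r)}$ is infinite. Bonk, Heinonen and Saksman \cite[Question~4.4]{BHS} asked whether this can be achieved at all points of a given planar null set, and Kovalev and Maldonado \cite{KM} achieved it for sets of Hausdorff dimension less than $1$. Theorem~\ref{expand} does so for every null set, in every dimension, apart from a purely unrectifiable subset. This subset cannot be dropped from the theorem. Indeed, Bishop \cite{Bi11} constructed a planar null set $E$ and a number $K_0>1$ such that every $K_0$-quasiconformal image of $E$ contains a nonconstant rectifiable curve. If \eqref{infinite} held on all of $E$, then $f^{-1}$ would have derivative zero along that curve, which is impossible.

The same method produces the opposite singularity.

\begin{theorem}\label{contract}
For every $n\ge2$ there is $K=K(n)$ with the following property. If $E\subset\R^n$ has Lebesgue measure zero, then there are a $K$-quasiconformal mapping $f\colon\R^n\to\R^n$ and a purely unrectifiable Borel set $N$ such that
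\begin{equation}\label{zero}
\lim_{y\to x}\frac{\abs{f(y)-f(x)}}{\abs{y-x}}=0\qquad\text{for every }x\in E\setminus N.
\end{equation}
\end{theorem}

Here $N$ is needed as soon as $E$ contains a segment. Both theorems apply to surfaces as well as curves.

\begin{corollary}\label{surfaces}
Let $E\subset\R^n$ have measure zero. The following statements hold for all $1\le k\le n-1$ and all countably $k$-rectifiable sets $M\subset E$ simultaneously.
\begin{enumerate}[(i)]
\item For the mapping of Theorem~\ref{expand}, if $\Hm^k(M)>0$, then $f(M)$ does not have $\sigma$-finite $\Hm^k$-measure.
\item For the mapping of Theorem~\ref{contract}, $\Hm^k(M\cap N)=0$ and $\Hm^k(f(M\setminus N))=0$.
\end{enumerate}
\end{corollary}

Ntalampekos and Romney \cite{NR} solved a problem of Gehring by constructing a quasiconformal mapping of $\R^3$ that takes a set of positive area in a plane to a set of area zero. Part (ii) extends their theorem to all dimensions, and from one plane to all rectifiable sets in a given null set.

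Our mappings are limits of successive small oscillating perturbations, in the manner of the corrugations of Nash and Kuiper \cite{Na,Ku}. Each perturbation adds distortion. The main task is to remove this distortion near $E$, without increasing it elsewhere, before the next one is made (Proposition~\ref{reset}). In space no measurable Riemann mapping theorem is available for this purpose. We use a convex function whose gradient is small and whose Hessian is large near $E$. It lowers the distortion except when the Hessian points along an axis of intermediate stretching. In that case a corrugation lowers the distortion. The latter step is a version of Iwaniec's discovery \cite{Iw} that the linear dilatation is not rank-one convex for $n\ge3$. In Theorem~\ref{contract}, the idea of shrinking most points at the expense of thin walls and then applying the law of large numbers comes from \cite{Ro,NR}.

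Two questions are not settled here. The first concerns curves that are rectifiable in the image but not in $E$; by \cite{Bi11}, a positive answer would require $K$ to be bounded away from $1$.

\begin{question}
Does every null set have a quasiconformal image that contains no nonconstant rectifiable curve?
\end{question}

\begin{question}
What is the infimum of the values of $K$ for which Theorem~\ref{contract} holds?
\end{question}

\section{Preliminaries}

We write $\norm{A}$ for the operator norm, $H(A)=\norm{A}\norm{A^{-1}}$ for the linear dilatation, and $\eta\otimes\xi$ for the matrix $v\mapsto\inn{\xi,v}\eta$. Smooth means $C^\infty$.

A \emph{tolerance} on an open set is a positive continuous function on it. In each construction below a tolerance is given first, and auxiliary objects (smooth approximations, covers, frequencies) are selected afterwards. The symbol $o$ denotes any quantity that these selections make smaller in norm than an arbitrarily given tolerance. The tolerance may depend on everything constructed earlier. The constants $C,c,L$ never depend on it, or on the auxiliary objects.

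Every open cover of an open set $\Omega\subset\R^n$ has a locally finite refinement by open sets $W\Subset\Omega$ that splits into $n+1$ families, called \emph{colors}, each consisting of disjoint sets. To see this, triangulate $\Omega$ finely and take the open stars of the vertices of the barycentric subdivision. There are smooth functions $\chi_W\colon\Omega\to[0,1]$, compactly supported in $W$, such that the sets $\{\chi_W=1\}$ still cover $\Omega$. We call this a \emph{colored cover}.

It is convenient to measure distortion with a polynomial. For $\det A>0$ put
\[
S=S(A)=AA^T-I,\qquad \Phi(A)=\tr S^4,\qquad G=G(A)=8S^3(I+S).
\]
Then
\begin{equation}\label{gradient}
\Phi((I+M)A)=\Phi(A)+\tr(GM)+O(\norm{M}^2),
\end{equation}
uniformly for bounded $A$ and $M$. The function $r\mapsto\Phi(\sqrt r A)$ is strictly convex and has a minimum at some $r>0$. Thus there is a unique positive multiple $\widehat A$ of $A$ that minimizes $\Phi$, and it depends continuously on $A$. Define
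\[
\Psi(A)=\Phi(\widehat A).
\]
This function is continuous and is unchanged when $A$ is multiplied on the right by a rotation or a positive scalar. Taking $M=tI$ in \eqref{gradient} shows that $\tr G(\widehat A)=0$. If $\Psi(A)\le\beta\le1/16$, then
\begin{equation}\label{PsiH}
\norm{S(\widehat A)}\le\beta^{1/4}\le\frac12,\qquad H(A)^2\le\frac{1+\beta^{1/4}}{1-\beta^{1/4}}\le3 .
\end{equation}

The next two lemmas contain the only use of the hypothesis $\abs{E}=0$. Functions of this kind are the usual tool for constructing nondifferentiable Lipschitz mappings. In the plane they come from the covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}, and results in higher dimensions were announced by Cs\"ornyei and Jones. We give a direct proof. The use of the Monge--Amp\`ere equation is suggested by Serre's estimate for positive divergence-free tensors \cite{Se}.

\begin{lemma}\label{MA}
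For every ball $B$ and every $\delta>0$ there is $\sigma>0$ with the following property. If $U\subset B$ is open and $\abs{U}<\sigma$, then there is $w\in C^{1,1}(B)$ such that $\abs{\nabla w}\le\delta$ and $0\le D^2w\le I$ a.e.\ in $B$, and $\Delta w\ge1/2$ a.e.\ in $U$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is less than the radius of $B$. Let $\mathcal U$ be the set of continuous convex functions on $\overline{2B}$ that vanish on the boundary. We use the following facts from Alexandrov's theory \cite[Ch.~2]{Fi}. For each finite measure $\mu$ on $2B$ there is a unique $u\in\mathcal U$ with $\abs{\partial u(X)}=\mu(X)$ for all Borel sets $X\subset 2B$. It depends continuously, in the uniform norm, on $\mu$ under weak convergence with bounded mass, and
\begin{equation}\label{alex}
\abs{u(x)}^n\le C(n,B)\,\mu(2B)\dist(x,\partial(2B)).
\end{equation}

Let $\psi\colon\R^n\to[0,1]$ be continuous with compact support in $U$. To $u\in\mathcal U$ assign the solution for $d\mu=\psi(x+\nabla u(x))\,dx$. The mapping $x\mapsto x+\nabla u(x)$ does not decrease distances, so $\mu(2B)\le\abs{U}$. Hence the solutions form a precompact set, by \eqref{alex}. The assignment is continuous, because uniform convergence of convex functions implies convergence of their gradients almost everywhere. Schauder's theorem gives a fixed point $u$. If $\sigma$ is small, then $2\abs{u}\le\delta^2$.

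Consider the Moreau envelope
\[
w(z)=\min_{x\in\overline{2B}}\Big(u(x)+\frac12\abs{z-x}^2\Big),\qquad z\in\R^n.
\]
It is a convex $C^{1,1}$ function with $0\le D^2w\le I$. The minimum is attained at $p(z)=z-\nabla w(z)$, and $p(z)=x$ if and only if $z-x\in\partial u(x)$. For $z\in B$, comparison with $x=z$ gives $\abs{\nabla w(z)}\le\delta$. In particular $p(B)\subset 2B$.

Suppose that the set $Z$ where $\psi=1$ and $\Delta w<1/2$ has positive measure. On $Z$ we have $\det D^2w<2^{-n}<\det Dp$. By the area formula, $p(Z)$ contains a compact set $X$ of positive measure at whose points $u$ is differentiable. Each $x\in X$ has the single preimage $x+\nabla u(x)$ under $p$. Therefore $Z'=p^{-1}(X)\subset Z$, $\abs{Z'}>0$, and $\partial u(X)=\nabla w(Z')$. This leads to the contradiction
\[
\abs{X}=\int_X\psi(x+\nabla u)\,dx=\abs{\nabla w(Z')}\le2^{-n}\abs{Z'}<\int_{Z'}\det Dp=\abs{X}.
\]
Thus $\Delta w\ge1/2$ a.e.\ on $\{\psi=1\}$. Let these sets exhaust $U$, and pass to a subsequence along which $\nabla w$ converges uniformly on $B$. The inequalities for $D^2w$ are linear, so they survive weak$^*$ convergence.
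\end{proof}

\begin{lemma}\label{field}
Let $V\subset\R^n$ be open, let $E\subset V$ have measure zero, and let $\epsilon$ be a tolerance on $V$. There are an open set $V'$ with $E\subset V'\subset V$, a locally Lipschitz mapping $v\colon V\to\R^n$, and a measurable field $P$ of symmetric matrices on $V$, such that $v$ and $P$ are smooth in $V'$ and
\[
\abs{v}\le\epsilon,\quad\norm{Dv-P}\le\epsilon,\quad 0\le P\le I\quad\text{a.e.\ in }V,\qquad\tr P\ge\frac12\quad\text{in }V'.
\]
\end{lemma}

\begin{proof}
Take a smooth locally finite partition of unity $\{\psi_i\}$ in $V$, with $\supp\psi_i$ contained in balls $B_i\Subset V$. Cover $E\cap B_i$ by an open set $U_i\subset B_i$ of small measure, and let $w_i$ be given by Lemma~\ref{MA}. Put
\[
v_0=\sum\psi_i\nabla w_i,\qquad P_0=\sum\psi_iD^2w_i,\qquad V'=V\setminus\bigcup(\supp\psi_i\setminus U_i).
\]
The set $V'$ is open and contains $E$. If the gradients $\nabla w_i$ are small enough, then $v_0$ and $P_0$ satisfy all the required inequalities almost everywhere, with $\epsilon/2$ in place of $\epsilon$.

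To gain smoothness, take a locally finite partition of unity $\{\zeta_l\}$ in $V'$ and mollifiers $\varrho_l$ with small supports. Define $v=\sum\zeta_l\,(v_0*\varrho_l)$ and $P=\sum\zeta_l\,(P_0*\varrho_l)$ in $V'$, and keep $v=v_0$, $P=P_0$ elsewhere. In $V'$ we have
\[
Dv-P=\sum\zeta_l\,(Dv_0-P_0)*\varrho_l+\sum(v_0*\varrho_l-v_0)\otimes\nabla\zeta_l .
\]
Thus the inequalities hold when the supports of the $\varrho_l$ are small enough. We may also require $\abs{v-v_0}\le\dist(\cdot,\R^n\setminus V')$. Then $v$ is locally Lipschitz in $V$, and $Dv=Dv_0$ a.e.\ outside $V'$.
\end{proof}

\section{Passage to the limit: Proof of Theorems \ref{expand} and \ref{contract}}

From now on the null set $E$ is fixed. Both theorems follow by iterating a single step, which we now describe.

\begin{definition}
A \emph{stage} is a pair $(f,\Omega)$, where $\Omega\supset E$ is open and $f$ is a sense-preserving bi-Lipschitz homeomorphism of $\R^n$ that is smooth in $\Omega$. Let $\epsilon$ be a tolerance on $\Omega$. A stage $(F,\Omega')$ is an \emph{$(\epsilon,L)$-modification} of $(f,\Omega)$ if $\Omega'\subset\Omega$, the mapping $F\circ f^{-1}$ is $L$-bi-Lipschitz, $F=f$ outside $\Omega$, and $\abs{F-f}\le\epsilon$ in $\Omega$.

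A \emph{corrector} for this modification is an $L$-Lipschitz function $\phi\colon\R^n\to\R$ that is smooth in $\Omega'$, vanishes outside $\Omega$, and satisfies $\abs{\phi}\le\epsilon$ in $\Omega$. For a unit vector $\tau$ put
\[
\ell_\tau=\log\frac{\abs{DF\,\tau}}{\abs{Df\,\tau}}\qquad\text{in }\Omega'.
\]
The modification \emph{expands by} $c\in\R$ if for every $\tau$ there is a corrector $\phi$ with $\ell_\tau\ge c+\partial_\tau\phi$ in $\Omega'$. It \emph{contracts by} $c$ if the same is true of $-\ell_\tau$.
\end{definition}

Since $\phi$ is small, the term $\partial_\tau\phi$ averages out along lines. A bounded number of successive modifications is again a modification: the tolerances, the correctors and the numbers $c$ add up, and $L$ stays bounded.

\begin{proposition}\label{step}
\begin{enumerate}[(a)]
\item For every $\beta\in(0,1/16]$ there are $\alpha\in(0,\beta)$, $c>0$ and $L$, depending only on $n$ and $\beta$, with the following property. Every stage with $\Psi(Df)<\alpha$ in $\Omega$ has, for every tolerance $\epsilon$, an $(\epsilon,L)$-modification that expands by $c$ and satisfies $\Psi(DF)<\alpha$ in $\Omega'$ and $\Psi(DF)<\beta$ a.e.\ in $\Omega$.
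\item There are $\alpha\in(0,1/16)$, $c>0$ and $L$, depending only on $n$, with the following property. Every stage with $\Psi(Df)<\alpha$ in $\Omega$ has, for every tolerance $\epsilon$, an $(\epsilon,L)$-modification that contracts by $c$ and satisfies $\Psi(DF)<\alpha$ in $\Omega'$.
\end{enumerate}
\end{proposition}

The proposition is proved in Sections \ref{secexp} and \ref{seccon}. We first deduce the results of the introduction.

\begin{proof}[Proof of Theorems \ref{expand} and \ref{contract}]
For Theorem~\ref{expand} we use part (a), with $\beta$ so small that $\Psi(A)\le\beta$ implies $H(A)^{n-1}\le K$. For Theorem~\ref{contract} we use part (b) and put $K=(2L^2)^{n-1}$. Fix a finite set $T$ that is $c/(4L)$-dense in the unit sphere.

Start with $f_0=\mathrm{id}$, $\Omega_0=\R^n$ and $r_0\equiv1$. Given $(f_k,\Omega_k)$ and $r_k$, apply the proposition with the tolerance $2^{-k}r_k$. This gives a stage $(f_{k+1},\Omega_{k+1})$ and correctors $\phi_k^\tau$, $\tau\in T$. For $x\in\Omega_{k+1}$ let $r_{k+1}(x)$ be the supremum of the numbers $r\le\min\{2^{-k-1},r_k(x)\}$ such that $B(x,r)\subset\Omega_{k+1}$ and
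\begin{equation}\label{osc}
\norm{Df_{k+1}(y)-Df_{k+1}(y')}\le\tfrac14\norm{Df_{k+1}(y')},\qquad
\abs{\nabla\phi_k^\tau(y)-\nabla\phi_k^\tau(y')}\le2^{-k}
\end{equation}
for all $y,y'\in B(x,r)$ and $\tau\in T$. Put $r_{k+1}=0$ elsewhere. This function is $1$-Lipschitz, and it is positive exactly on $\Omega_{k+1}$.

All mappings after $f_{j+1}$ agree with it outside $\Omega_{j+1}$. Hence their derivatives agree with $Df_{j+1}$ a.e.\ on $\Omega_j\setminus\Omega_{j+1}$. It follows from \eqref{PsiH} that every $f_k$ is $K$-quasiconformal. The sequence converges uniformly to a mapping $f$ at bounded distance from the identity. By the convergence theorem for quasiconformal mappings \cite[\S\S21, 37]{Va}, $f$ is $K$-quasiconformal.

Let $E^*=\bigcap\Omega_k\supset E$, and let $x\in E^*$. For $0<\abs{y-x}<1$ choose $k$ with $r_{k+1}(x)\le\abs{y-x}<r_k(x)$. By \eqref{osc} and the inequality $H(Df_k(x))\le2$, the ratio of $\abs{f_k(y)-f_k(x)}$ to $\norm{Df_k(x)}\abs{y-x}$ lies between $1/4$ and $2$. Also, $f_{k+1}\circ f_k^{-1}$ is $L$-bi-Lipschitz, $\abs{f-f_{k+1}}\le2^{-k}r_{k+1}$, and $r_{k+1}(y)\le2\abs{y-x}$. Therefore
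\begin{equation}\label{quotient}
\frac{\norm{Df_k(x)}}{4L}-\frac3{2^k}\le\frac{\abs{f(y)-f(x)}}{\abs{y-x}}\le2L\norm{Df_k(x)}+\frac3{2^k}.
\end{equation}
Here $k\to\infty$ as $y\to x$. Let $N$ be the Borel set of points $x\in E^*$ at which $\norm{Df_k(x)}$ does not tend to $\infty$ in case (a), or to $0$ in case (b). By \eqref{quotient}, it remains to show that $N$ is purely unrectifiable.

Every rectifiable curve is covered by countably many $C^1$ arcs, up to a set of length zero \cite[Ch.~15]{Ma}. It therefore suffices to consider a $C^1$ arc $\gamma\colon[a,b]\to\R^n$, parametrized by arclength, with $\abs{\gamma'-\tau}\le c/(2L)$ for some $\tau\in T$. Put $X_k=(\phi_k^\tau\circ\gamma)'$, so that $\abs{X_k}\le L$ a.e. For $t\in\gamma^{-1}(E^*)$ we have
\[
\pm\log\abs{Df_m(\gamma(t))\,\tau}\ge\frac{mc}2+\sum_{k<m}X_k(t),
\]
with the plus sign in case (a) and the minus sign in case (b). Thus we only need to prove that
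\begin{equation}\label{lln}
\frac1m\sum_{k<m}X_k\to0\qquad\text{a.e.\ on }\gamma^{-1}(E^*).
\end{equation}

Let $\mathcal D_k$ be the family of maximal half-open dyadic subintervals $J$ of $[a,b)$ such that $2\abs{J}\le\inf_Jr_k\circ\gamma$. These intervals partition $[a,b)\cap\gamma^{-1}(\Omega_k)$, and each interval of $\mathcal D_{k+1}$ lies in one of $\mathcal D_k$. For large $k$, maximality gives $r_k\circ\gamma\le6\abs{J}$ on $J\in\mathcal D_k$. Let $\Ex_k$ be the operator that averages a function over the intervals of $\mathcal D_k$ and leaves it unchanged elsewhere. These operators are conditional expectations for an increasing sequence of $\sigma$-algebras. Hence $\Ex_{k+1}X_k-\Ex_kX_k$ are bounded martingale differences, and their arithmetic means tend to zero almost everywhere.

On $\gamma^{-1}(E^*)$, the bound $\abs{\phi_k^\tau}\le2^{-k}r_k$ gives $\abs{\Ex_kX_k}\le12\cdot2^{-k}$ for large $k$. On the same set $\Ex_{k+1}X_k-X_k\to0$, by \eqref{osc} and the continuity of $\gamma'$. This proves \eqref{lln}.
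\end{proof}

\begin{proof}[Proof of Corollaries \ref{surfaces} and \ref{lines}]
Up to an $\Hm^k$-null set, $M$ lies in countably many $k$-dimensional $C^1$ submanifolds. Fubini's theorem in local coordinates shows that $\Hm^k(M\cap N)=0$. If a mapping has derivative zero at every point of a set of $\sigma$-finite $\Hm^k$-measure, then the image of this set is $\Hm^k$-null. Indeed, for each $\varepsilon>0$ the set is an increasing union of subsets on which the mapping is locally $\varepsilon$-Lipschitz. Applying this to $f$ on $M\setminus N$ proves part (ii) of Corollary~\ref{surfaces}. Applying it to $f^{-1}$ on $f(M\setminus N)$ proves part (i).

In Corollary~\ref{lines}, (i) implies (ii) by taking $E=\R\times Y$ and letting $M$ be a segment. The converse is absolute continuity on almost every line.
\end{proof}

\section{Removal of distortion near a null set}

The proof of Proposition~\ref{step} rests on the following result. The field $Q$ and the cutoff $\chi$ are needed only for part (b).

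\begin{proposition}\label{reset}
Let $0<\alpha<\beta\le1/16$ and $\sigma>0$. There is $L=L(n,\alpha,\beta,\sigma)$ with the following property. Let $(f,\Omega)$ be a stage, let $Q$ be a continuous field of positive definite symmetric matrices on $\Omega$, and suppose that $\Psi(Df\,Q)<\beta$ in $\Omega$. Let $\chi\colon\Omega\to[0,1]$ be smooth. Then for every tolerance $\epsilon$ there is an $(\epsilon,L)$-modification $(F,\Omega')$ such that
\begin{enumerate}[(i)]
\item $\Psi(DF\,Q)\le\Psi(Df\,Q)+\epsilon$ a.e.\ in $\Omega$;
\item $\Psi(DF\,Q)<\alpha$ at all points of $\Omega'$ where $\chi=1$;
\item $F=f$ where $\chi=0$;
\item if $Q\equiv I$, the modification expands by $-\sigma$.
\end{enumerate}
\end{proposition}

We begin with three lemmas about matrices. Define $q(A,\xi,\eta)$ by the expansion
\[
\Phi((I+t\,\eta\otimes\xi)A)=\Phi(A)+t\inn{G\xi,\eta}+t^2q(A,\xi,\eta)+O(t^3).
\]

\begin{lemma}\label{concave}
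Suppose that $A=\widehat A$, $S\ne0$, and $Sz=0$ for a unit vector $z$. Then there are vectors $\xi,\eta$, arbitrarily close to $z$, such that
\[
G\xi\ne0,\qquad\inn{G\xi,\eta}=0,\qquad q(A,\xi,\eta)<0.
\]
\end{lemma}

\begin{proof}
Put $\zeta=(I+S)\xi$ and $X=\eta\otimes\zeta+\zeta\otimes\eta$. Replacing $A$ by $(I+t\,\eta\otimes\xi)A$ changes $S$ into $S+tX+t^2\inn{\zeta,\xi}\,\eta\otimes\eta$. Hence
\[
q=4\inn{\zeta,\xi}\inn{S^3\eta,\eta}+4\tr(S^2X^2)+2\tr(SXSX).
\]
Since $\tr S^3(I+S)=0$ and $I+S>0$, the matrix $S$ has eigenvalues of both signs. So there is a vector $b\ne0$ in the range of $S$ such that
\begin{equation}\label{isotropic}
\inn{S^3(I+S/2)b,b}=0.
\end{equation}
Let $a=-(I+S/2)b$. For small $h>0$ take $\eta=z+hb$ and $\zeta=z+ha$; then $\xi=z+O(h)$. We have $G\xi=8S^3\zeta=8hS^3a\ne0$, and $\inn{G\xi,\eta}=0$ by \eqref{isotropic}.

Next, $SX=h\,S(a+b)\otimes z+O(h^2)$. It follows that $\tr(S^2X^2)=h^2\abs{S(a+b)}^2+O(h^3)$ and, because $Sz=0$, that $\tr(SXSX)=O(h^3)$. By \eqref{isotropic}, $\inn{S^3b,b}=-\frac12\abs{S^2b}^2$, while $\abs{S(a+b)}^2=\frac14\abs{S^2b}^2$. Therefore
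\[
q=-h^2\abs{S^2b}^2+O(h^3)<0.\qedhere
\]
\end{proof}

Our corrugations will have differentials of the form
\begin{equation}\label{Mform}
M=(t\cos\theta\;\eta+t^2\cos2\theta\;\eta')\otimes\xi .
\end{equation}
The second harmonic makes $\Phi$ decrease for every $\theta$, including the zeros of $\cos\theta$.

\begin{lemma}\label{uniform}
For every $\alpha>0$ there are positive constants $\rho,c_0,C_0,t_0$ with the following property. Suppose that $A_0=\widehat{A_0}$, $\alpha\le\Psi(A_0)\le1/16$, and $\abs{S(A_0)z}\le\rho$ for a unit vector $z$. Then there are a vector $\xi$ and continuous functions $\eta(A)$, $\eta'(A)$, defined for $\norm{A-A_0}\le\rho$, such that
\begin{equation}\label{bounds}
\abs{\xi}\le2,\qquad\abs{\eta-z}\le\frac1{10},\qquad\abs{\eta'}\le C_0,
\end{equation}
and the matrices \eqref{Mform} satisfy $\Phi((I+M)A)\le\Phi(A)-c_0t^2$ for all $\theta\in\R$ and $0\le t\le t_0$.
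\end{lemma}

\begin{proof}
The pairs $(A_0,z)$ in question for which $S(A_0)z=0$ form a compact set, which is empty when $n=2$. Fix such a pair and take $\xi,\eta_0$ from Lemma~\ref{concave}, within $1/30$ of $z$. For $A$ near $A_0$ let $\eta(A)$ be the orthogonal projection of $\eta_0$ onto $(G(A)\xi)^\perp$. Then $q=q(A,\xi,\eta(A))$ is negative. Put
\[
\eta'(A)=-\frac q2\,\frac{G(A)\xi}{\abs{G(A)\xi}^2}.
\]
Uniformly in $\theta$ and in $A$ near $A_0$,
\[
\Phi((I+M)A)-\Phi(A)=t^2\Big(q\cos^2\theta-\frac q2\cos2\theta\Big)+O(t^3)=\frac q2\,t^2+O(t^3).
\]
The same $\xi,\eta,\eta'$ therefore serve all pairs in a neighborhood of $(A_0,z)$. Finitely many such neighborhoods cover the compact set. If $\rho$ is small, they also cover all pairs with $\abs{S(A_0)z}\le\rho$.
\end{proof}

\begin{lemma}\label{loglemma}
Let $e,z$ be unit vectors, and let $M$ be given by \eqref{Mform} and \eqref{bounds}. For small $t\ge0$,
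\[
\log\abs{e+Me}\ge\inn{Me,e}+\frac38t^2\cos^2\theta\,\inn{\xi,e}^2-8t^2\inn{z,e}^2-Ct^3,
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
For a small vector $d$ we have $\log\abs{e+d}=\inn{d,e}+\frac12\abs{d}^2-\inn{d,e}^2+O(\abs{d}^3)$. When $d=Me$, the quadratic part equals
\[
\tfrac12t^2\cos^2\theta\,\inn{\xi,e}^2\big(\abs{\eta}^2-2\inn{\eta,e}^2\big)+O(t^3).
\]
By \eqref{bounds}, $\abs{\eta}^2-2\inn{\eta,e}^2\ge\frac34-4\inn{z,e}^2$.
\end{proof}

We now describe the perturbations. Let $(f,\Omega)$ be a stage, let $E\subset\Omega'\subset\Omega$ with $\Omega'$ open, and let $u\colon\Omega\to\R^n$ be locally Lipschitz, and smooth in $\Omega'$. We say that $u$ is a \emph{small field with matrix $M$} if
\[
u=o,\qquad Du=(M+o)Df\quad\text{a.e.\ in }\Omega .
\]
We always arrange that $\abs{u}\le\dist(\cdot,\R^n\setminus\Omega)$ and extend $u$ by zero. If $\norm{M}\le1/4$, then $u\circ f^{-1}$ is $\frac12$-Lipschitz on $\R^n$. Hence $(f+u,\Omega')$ is an $(o,2)$-modification, with $D(f+u)=(I+M+o)Df$.

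Call a function, which may depend on $\tau$, \emph{negligible} if it equals $\partial_\tau\phi+o$ in $\Omega'$ for a corrector $\phi=o$ whose Lipschitz constant is independent of the stage and of the tolerance. Write $e=Df\tau/\abs{Df\tau}$. If $H(Df)\le2$ and $u$ is a small field with matrix $M$, $\norm{M}\le C$, then
\begin{equation}\label{negl}
\inn{Me,e}\quad\text{is negligible}.
\end{equation}
Indeed, $\phi=\inn{u,Df\tau}/\abs{Df\tau}^2$ satisfies $\phi=o$, $\abs{\nabla\phi}\le2\norm{M}+o$ and $\partial_\tau\phi=\inn{Me,e}+o$, uniformly in $\tau$. We use two kinds of small fields.

\smallskip
\noindent\emph{Fields adapted to $E$.} Apply Lemma~\ref{field} to the null set $f(E)\subset f(\Omega)$. Put $\Omega'=f^{-1}(V')$ and write $P$ for $P\circ f$. Then $v\circ f$ is a small field with matrix $P$. If a smooth matrix field $B$ on $\Omega$ is given beforehand, then $B\,(v\circ f)$ is a small field with matrix $BP$. By \eqref{negl}, the function
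\[
p=\inn{Pe,e}\ge\abs{Pe}^2
\]
is negligible when $H(Df)\le2$. Take a colored cover of $\Omega'$ on whose sets $P$ is constant up to $o$. In each set $W$ pick a point $x_W$, and let $z_W$ be a unit eigenvector of $P(x_W)$ for the largest eigenvalue. Then
\begin{equation}\label{zW}
P\ge\frac1{2n}\,z_W\otimes z_W-o\quad\text{and}\quad\inn{z_W,e}^2\le2np+o\qquad\text{in }W.
\end{equation}

\smallskip
\noindent\emph{Corrugations.} Suppose that for each set $W$ of one color we are given a vector $\xi$ and smooth vector fields $a_1,a_2$ with compact support in $W$. Put
\[
u=\frac1{\lambda}\Big(a_1\sin\theta+\frac{a_2}2\sin2\theta\Big),\qquad\theta=\lambda\inn{\xi,f}\qquad\text{in }W,
\]
and $u=0$ outside these sets. If the frequencies $\lambda=\lambda_W$ are large, then $u$ is a small field with matrix $(a_1\cos\theta+a_2\cos2\theta)\otimes\xi$. A corrugation is smooth, so it does not shrink the open set of the stage.

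\smallskip
Below, the coefficients $B$, $a_1$, $a_2$ are products of smooth cutoff functions and continuous fields. It is understood that the continuous factors are first replaced by smooth ones, with error $o$.

\begin{proof}[Proof of Proposition~\ref{reset}]
Take the constants of Lemma~\ref{uniform} for $\alpha/2$, and fix a small $t>0$. In this proof $C$ depends only on $n$ and $\alpha$. We describe a \emph{round} of $n+2$ perturbations. Let $A=\widehat{Df\,Q}$ and $G=G(A)$; these fields and $e$ refer to the beginning of the round. Adding a small field with matrix $M$ changes $\Psi(Df\,Q)$ into a value at most $\Phi((I+M)A)+o$, and similarly for the later perturbations.

First add the field adapted to $E$ with $B=-t\chi G$. Its matrix is $M=-t\chi GP$. Since $\norm{GP}^2\le\tr(GP^2G)\le\tr(GPG)$, formula \eqref{gradient} gives
\begin{equation}\label{descent}
\Phi((I+M)A)\le\Phi(A)-\frac t2\,\chi\tr(GPG)\qquad\text{a.e.\ in }\Omega .
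\end{equation}

Choose the colored cover of $\Omega'$ so that \eqref{zW} holds and $A$, too, is constant up to $o$ on each set. Call $W$ \emph{active} if
\[
\Psi(A(x_W))\ge\alpha/2\quad\text{and}\quad\abs{S(A(x_W))z_W}\le\rho .
\]
For an active set, Lemma~\ref{uniform} provides $\xi,\eta,\eta'$. Go through the colors one after another, each time adding the corrugation with
\[
a_1=t\chi\chi_W\,\eta(A'),\qquad a_2=(t\chi\chi_W)^2\,\eta'(A')
\]
on the active sets of that color. Here $A'$ is the matrix $\widehat{Df'\,Q}$ for the current mapping $f'$, which is also used to define $\theta$. All matrices $M$ in the round have norm at most $Ct$. Hence $\norm{A'-A(x_W)}\le\rho$ in $W$ if $t$ is small. By Lemma~\ref{uniform}, the corrugation lowers $\Psi$ by at least $c_0(t\chi\chi_W)^2-o$ in $W$.

Let $F$ be the mapping at the end of the round. No perturbation increases $\Psi$ by more than $o$, and all of them vanish where $\chi=0$. Moreover,
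\begin{equation}\label{progress}
\Psi(DF\,Q)<\max\{\alpha,\ \Psi(Df\,Q)-c_0t^2/2\}\qquad\text{in }\Omega'\cap\{\chi=1\}.
\end{equation}
To see this at a point $x$, choose $W$ with $\chi_W(x)=1$. The claim is clear if $W$ is active or if $\Psi(A(x_W))<\alpha/2$. In the remaining case \eqref{PsiH} gives $\abs{Gz_W}\ge4\abs{S^3z_W}\ge4\abs{Sz_W}^3>4\rho^3$ at $x_W$. Then \eqref{zW} and \eqref{descent} show that the first perturbation lowers $\Psi$ at $x$ by at least $4t\rho^6/n-o$. This exceeds $c_0t^2$ for small $t$.

Suppose now that $Q\equiv I$. Then all mappings in the round have $H\le2$. The first perturbation changes $\log\abs{Df\tau}$ by at least
\[
-Ct\abs{Pe}-o\ge-t^3-Cp/t-o .
\]
Before each corrugation, the current direction $e'=Df'\tau/\abs{Df'\tau}$ is within $Ct$ of $e$. By Lemma~\ref{loglemma} and \eqref{zW}, the corrugation changes $\log\abs{Df'\tau}$ by at least
\[
\inn{Me',e'}-Ct^2p-Ct^3 .
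\]
The functions $p$ and $\inn{Me',e'}$ are negligible. Thus the round expands by $-Ct^3$, with a constant $L$ that depends on $t$.

Perform $m=\lceil2\beta/(c_0t^2)\rceil$ rounds, with tolerances so small that the inequality $\Psi<\beta$ persists. Properties (i) and (iii) are clear, and (ii) follows from \eqref{progress}. If $Q\equiv I$, the resulting modification expands by $-Cmt^3$. This is greater than $-\sigma$ when $t$ is small.
\end{proof}

\section{Expansion: Proof of Proposition \ref{step}(a)}\label{secexp}

Let $s>0$ be small. Take $\Omega'$, $P$, $p$ and a colored cover for which \eqref{zW} holds. This time the field adapted to $E$ is not added to $f$; it only supplies the vectors $z_W$. For each color and each of the $n$ coordinate vectors $\xi$, add the corrugation with
\[
a_1=s\chi_Wz_W,\qquad a_2=0 .
\]
There are $n(n+1)$ corrugations, so every intermediate mapping $f'$ satisfies $Df'=(I+O(s))Df$. If $s$ and $\alpha$ are small in terms of $n$ and $\beta$, then $\Psi(Df')<\beta$ throughout.

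Let $e'$ be the current direction, as before. By Lemma~\ref{loglemma} and \eqref{zW}, one corrugation changes $\log\abs{Df'\tau}$ by at least
\[
\inn{Me',e'}+\frac3{16}s^2\sum_W\chi_W^2(1+\cos2\theta)\inn{\xi,e'}^2-Cs^2p-Cs^3 .
\]
The sum runs over the sets of the given color, and $C=C(n)$. The functions $\inn{Me',e'}$ and $p$ are negligible. So is $\sum_W\chi_W^2\cos2\theta\,\inn{\xi,e'}^2$, by \eqref{negl} applied to the corrugation with $a_1=0$, $a_2=\chi_W^2\xi$ and the same frequencies.

Now add these estimates over all colors and all $\xi$. Every point of $\Omega'$ lies in some set $\{\chi_W=1\}$. Also $e'=e+O(s)$ and $\sum_\xi\inn{\xi,e}^2=1$. The total change is therefore at least $\frac3{16}s^2-Cs^3$ plus a negligible function. For small $s$, this modification expands by $s^2/8$.

Finally apply Proposition~\ref{reset} with $Q\equiv I$, $\chi\equiv1$, $\sigma=s^2/16$, and a tolerance so small that the inequality $\Psi<\beta$ is preserved. The two modifications together expand by $c=s^2/16$ and have all the required properties. \qed

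\section{Contraction: Proof of Proposition \ref{step}(b)}\label{seccon}

In this section $C$ depends only on $n$. Fix $\alpha,s>0$ so small that
\begin{equation}\label{rightmult}
\Psi(A)<\alpha\ \text{ and }\ \norm{M}\le s\qquad\text{imply}\qquad\Psi(A(I+M))<1/16 .
\end{equation}
Let $L_0$ be the constant of Proposition~\ref{reset} for this $\alpha$, with $\beta=1/16$ and $\sigma=1$.

Fix a smooth $\Z^n$-periodic function $b$ with $0\le b\le\log2$ and mean value $2c_1>0$, supported in the set $\{\dist(\cdot,\Z^n)<1/10\}$. By Weyl's equidistribution theorem, the averages of $b$ over long segments in a direction with rationally independent coordinates converge uniformly to $2c_1$. So there are a length $a\ge1$ and a nonempty open set $U$ of directions such that $b$ has average at least $c_1$ on every segment of length $a$ with direction in $U$. Choose a finite set $\mathcal R$ of rotations such that for every unit vector $\tau$ some $R\in\mathcal R$ has $R\tau\in U$. Put $m=(n+1)\,\#\mathcal R$.

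Let $0<\delta<1/20$ be a constant to be determined. Define $\Theta(y)=\omega(\abs{y})\,y$, where $\omega$ is smooth, $\omega=1/2$ on $[0,1-\delta]$, $\omega=1$ on $[1,\infty)$, and $0\le\omega'\le1/\delta$. This is a diffeomorphism, and the singular values of $D\Theta$ lie in $[1/2,2/\delta]$.

We first shrink many small balls. Take a colored cover of $\Omega$. For each $W$ choose a smooth function $\widetilde\chi_W\colon\Omega\to[0,1]$ with compact support in $W$ that equals $1$ near $\supp\chi_W$. Number the pairs consisting of a color and a rotation $R\in\mathcal R$ by $i=1,\dots,m$. For each $W$ of the color in the $i$th pair, choose a frequency $\lambda=\lambda_{W,R}$. The $i$th \emph{family of balls} consists, for all these $W$, of the components of
\[
\{x\colon\dist(\lambda Rx,\Z^n)<1/5\}
\]
that meet $\supp\chi_W$. For large $\lambda$ the doubles of these balls lie in $\{\widetilde\chi_W=1\}$. Put $h_i(x)=x_0+r\Theta((x-x_0)/r)$ in each ball $B(x_0,r)$ of the family, and $h_i(x)=x$ elsewhere. Then
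\[
h=h_1\circ\dots\circ h_m
\]
is a $(2/\delta)^m$-bi-Lipschitz homeomorphism of $\R^n$. It is a diffeomorphism of $\Omega$ and the identity outside $\Omega$.

The frequencies are chosen successively for $i=1,\dots,m$. We take them so large that $h(x)=x+o$, and so that for each ball $B=B(x_0,r)$ of the $i$th family the mapping $h_{i+1}\circ\dots\circ h_m$ and its inverse move the points of $2B$ by less than $\delta r$. For $j=2,3$ let $\Sigma_j$ be the union of the shells
\[
\big\{x\colon\big|\abs{x-x_0}-r\big|\le j\delta r\big\}
\]
over all balls of all families. These sets are relatively closed in $\Omega$. By the chain rule,
\begin{equation}\label{scalar}
Dh(x)=2^{-\nu(x)}I\qquad\text{for }x\in\Omega\setminus\Sigma_2,
\end{equation}
where $\nu(x)$ is at least the number of our balls $B$ with $x\in\frac12B$. Since $Df(h(x))=(I+o)Df(x)$ and $H(Df)\le2$, the stage $(F_0,\Omega_0)=(f\circ h,\Omega)$ is an $(o,\delta^{-C})$-modification of $(f,\Omega)$.

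Next we remove the distortion created in the shells. Let $\Lambda=(Dh^TDh)^{1/2}$. Choose an integer $J\le C\log(1/\delta)$ such that $\norm{\Lambda^{1/J}-I}\le s$, and put $Q_j=\Lambda^{j/J-1}$ for $0\le j\le J$. Let $\chi$ be a smooth cutoff that equals $1$ on $\Sigma_2$ and $0$ outside $\Sigma_3$. We construct successive modifications $(F_j,\Omega_j)$ with
\begin{equation}\label{induct}
\Psi(DF_j\,Q_j)<\alpha\qquad\text{in }\Omega_j .
\end{equation}
For $j=0$ this holds because $Dh\,\Lambda^{-1}$ is a rotation. Suppose that it holds for $j-1$. By \eqref{rightmult}, $\Psi(DF_{j-1}Q_j)<1/16$. Outside $\Sigma_2$ this quantity equals $\Psi(DF_{j-1}Q_{j-1})$, by \eqref{scalar}. Apply Proposition~\ref{reset} with $Q_j$, $\chi$, and a tolerance less than $\alpha-\Psi(DF_{j-1}Q_{j-1})$. Then \eqref{induct} follows from (ii) on $\Sigma_2$, and from (i) and continuity elsewhere.

Let $(F,\Omega')=(F_J,\Omega_J)$. Since $Q_J=I$, we have $\Psi(DF)<\alpha$ in $\Omega'$. The mapping $F\circ f^{-1}$ is bi-Lipschitz with constant $\delta^{-C}L_0^J$. Hence
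\begin{equation}\label{crude}
\abs{\ell_\tau}\le C\log(1/\delta)\qquad\text{in }\Omega'.
\end{equation}
Outside $\Sigma_3$ we have $F=f\circ h$, so that $-\ell_\tau=\nu\log2+o$ there.

It remains to average along lines. Let $b_\delta$ be a smooth $\Z^n$-periodic function with values in $[0,1]$ that equals $1$ where $\abs{5\dist(\cdot,\Z^n)-1}\le3\delta$ and vanishes where this quantity exceeds $6\delta$. The preceding estimates give
\begin{equation}\label{pointwise}
-\ell_\tau(x)\ge\sum_{W,R}\Big(\chi_W(x)\,b(\lambda Rx)-C\log(1/\delta)\,\widetilde\chi_W(x)\,b_\delta(\lambda Rx)\Big)-o
\end{equation}
in $\Omega'$. At each point at most $m$ terms of the sum are nonzero.

For a smooth periodic function $g$ define
\[
\overline g(y)=\frac1a\int_0^ag(y+tR\tau)\,dt,\qquad g^*(y)=\frac1a\int_0^a(a-t)\,g(y+tR\tau)\,dt .
\]
The derivative of $g^*$ in the direction $R\tau$ is $\overline g-g$. The functions $\lambda^{-1}\chi_W(x)\,b^*(\lambda Rx)$ and $\lambda^{-1}\widetilde\chi_W(x)\,b_\delta^*(\lambda Rx)$ can thus serve as correctors. They show that replacing $b$ and $b_\delta$ in \eqref{pointwise} by $\overline b$ and $\overline{b_\delta}$ changes the sum by a negligible function.

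A line meets a spherical shell of radius at most $1$ and thickness $C\delta$ in a set of length $O(\sqrt\delta)$. Hence $\overline{b_\delta}\le C\sqrt\delta$. For every $x$ and $\tau$ the sum has a term with $\chi_W(x)=1$ and $R\tau\in U$, and in that term $\overline b\ge c_1$. Therefore, up to a negligible function,
\[
-\ell_\tau\ge c_1-C\sqrt\delta\,\log(1/\delta).
\]
Choose $\delta=\delta(n)$ so that the right side exceeds $c_1/2$. Then $(F,\Omega')$ contracts by $c=c_1/4$, and $L$ depends only on $n$. \qed

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Differentiability of Lipschitz functions, structure of null sets, and other problems}, Proceedings of the International Congress of Mathematicians, Vol.~III, Hindustan Book Agency, New Delhi, 2010, 1379--1394.

\bibitem{BMT} Z. M. Balogh, R. Monti and J. T. Tyson, \emph{Frequency of Sobolev and quasiconformal dimension distortion}, J. Math. Pures Appl. \textbf{99} (2013), 125--149.

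\bibitem{BTW} Z. M. Balogh, J. T. Tyson and K. Wildrick, \emph{Quasiconformal mappings that highly distort dimensions of many parallel lines}, Ann. Acad. Sci. Fenn. Math. \textbf{42} (2017), 61--72.

\bibitem{Bi99} C. J. Bishop, \emph{A quasisymmetric surface with no rectifiable curves}, Proc. Amer. Math. Soc. \textbf{127} (1999), 2035--2040.

\bibitem{Bi11} C. J. Bishop, \emph{A set containing rectifiable arcs QC-locally but not QC-globally}, Pure Appl. Math. Q. \textbf{7} (2011), 121--138.

\bibitem{BHW} C. J. Bishop, H. Hakobyan and M. Williams, \emph{Quasisymmetric dimension distortion of Ahlfors regular subsets of a metric space}, Geom. Funct. Anal. \textbf{26} (2016), 379--421.

\bibitem{BHS} M. Bonk, J. Heinonen and E. Saksman, \emph{The quasiconformal Jacobian problem}, In the tradition of Ahlfors and Bers, III, Contemp. Math. \textbf{355} (2004), 77--96.

\bibitem{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. \textbf{315} (1999), 641--710.

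\bibitem{Fi} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem{Ge} F. W. Gehring, \emph{The definitions and exceptional sets for quasiconformal mappings}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{281} (1960).

\bibitem{Iw} T. Iwaniec, \emph{The failure of lower semicontinuity for the linear dilatation}, Bull. London Math. Soc. \textbf{30} (1998), 55--61.

\bibitem{KM} L. V. Kovalev and D. Maldonado, \emph{Mappings with convex potentials and the quasiconformal Jacobian problem}, Illinois J. Math. \textbf{49} (2005), 1039--1060.

\bibitem{KO} L. V. Kovalev and J. Onninen, \emph{Variation of quasiconformal mappings on lines}, Studia Math. \textbf{195} (2009), 257--274.

\bibitem{Ku} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings. I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

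\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{NR} D. Ntalampekos and M. Romney, \emph{On the inverse absolute continuity of quasiconformal mappings on hypersurfaces}, Amer. J. Math. \textbf{143} (2021), 1633--1659.

\bibitem{Ro} M. Romney, \emph{Singular quasisymmetric mappings in dimensions two and greater}, Adv. Math. \textbf{351} (2019), 479--494.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{Va} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. \textbf{229}, Springer, 1971.

\end{thebibliography}

\end{document}
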